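\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\rev}{\mathrm{rev}}

\title{\bf Private Shortest-Path Distances in Polynomial Time\\ below the $\sqrt n$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the release of shortest-path distances in a public $n$-vertex graph whose edge weights must be kept differentially private. On general graphs, the smallest known additive error for all pairs has been $\tO(\sqrt n)$ under approximate privacy and $\tO(n^{2/3})$ under pure privacy. We give \emph{polynomial-time} algorithms with errors $\tO(n^{1/3})$ and $\tO(\sqrt n)$, respectively, for directed or undirected graphs with unbounded weights. Both rest on a polynomial-time, purely private algorithm that releases all distances from one source with polylogarithmic error. It runs the exponential mechanism on scores whose sensitivity is controlled by a congestion envelope, much as Klopp and Zadik use a degree envelope for node-private community detection. To make this efficient, we replace an exponential search over intermediate vertices by log-concave sampling and random thinning. For $k\le\sqrt n/2$ sources the resulting error $\tO(\sqrt k)$ is optimal up to logarithmic factors, even among inefficient mechanisms. For all pairs, a gap between $n^{1/4}$ and $n^{1/3}$ remains.
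\end{abstract}

\tableofcontents

\section{Introduction}

A road map is public, but the travel times on it are computed from the movements of individual drivers. Sealfon \cite{Sea16} modeled this situation by a public graph with private edge weights, in which two weight vectors are neighbors if they differ by at most one in $\ell_1$. He asked how accurately the pairwise distances can be released \cite{Sea16,Sea20}. Each distance has sensitivity one. The difficulty is that a single edge can lie on almost all shortest paths.

\paragraph{Known benchmarks.}
Adding noise to each weight gives error $\tO(n)$, and on trees polylogarithmic error is possible \cite{Sea16}. Chen et al.\ \cite{CGK23} and Fan, Li and Li \cite{FLL22} sampled hub vertices and obtained error $\tO(\sqrt n)$ under approximate privacy. The former also obtained $\tO(n^{2/3})$ under pure privacy. For bounded weights they lowered these exponents to $\sqrt2-1\approx0.41$ and $(\sqrt{17}-3)/2\approx0.56$. Bodwin et al.\ \cite{BDG24} proved a lower bound of $\widetilde\Omega(n^{1/4})$ and left the gap to $\sqrt n$ as an open problem.

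Better upper bounds are known for graphs with small separators \cite{DFL25}. A recent preprint \cite{RED26} approaches the problem through recursive edge decompositions and checks that the lower bound holds for planar graphs. For general graphs, we know of no established improvement on \cite{CGK23,FLL22}.\footnote{The preprint \cite{Pre24} announced error $\tO(n^{1/4})$. To our knowledge that claim was withdrawn, and \cite{DFL25} lists $\tO(\sqrt n)$ as the best bound.} Even for a single source, the best bounds we know of come from hub sampling and are polynomial in $n$.

\paragraph{The challenge of private paths.}
On a tree the paths are public, so distances are linear in the weights and noise can be shared along long segments. In a general graph the shortest-path tree depends on the weights. It cannot be published, because releasing near-shortest paths forces error $\Omega(n)$ \cite{Sea16}. Computing distances from noisy weights also fails: the minimization selects edges with negative noise, and the bias can grow linearly along a path. An algorithm has to benefit from the shortest-path tree without revealing it.

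\paragraph{Questions addressed in this paper.}
We consider the following two questions.
\begin{quote}\centering
\textit{Can an efficient algorithm release the distances from one source\\ nearly as accurately in a general graph as in a tree?}\\[1mm]
\textit{Can an efficient algorithm release all distances with error polynomially below $\sqrt n$?}
\end{quote}

\subsection{Main contribution}

We answer both questions affirmatively. The table gives the additive errors for constant privacy budget, up to logarithmic factors. All of our algorithms run in polynomial time.

\begin{center}
\begin{tabular}{llccc}
\toprule
Task & Privacy & Hub sampling \cite{CGK23,FLL22} & This paper & Lower bound\\
\midrule
One source & pure & $n^{1/2}$ & $1$ & $1$\\
One source & approximate & $n^{1/3}$ & $1$ & $1$\\
All pairs & pure & $n^{2/3}$ & $n^{1/2}$ & $n^{1/4}$ \cite{BDG24}\\
All pairs & approximate & $n^{1/2}$ & $n^{1/3}$ & $n^{1/4}$ \cite{BDG24}\\
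\bottomrule
\end{tabular}
\end{center}

The all-pairs bounds also improve on those of \cite{CGK23} for bounded weights. For $k\le\sqrt n/2$ sources we determine the optimal error under approximate privacy, namely $\widetilde\Theta(\sqrt k/\eps)$, and attain it efficiently. We do not determine the optimal exponent for all pairs. We have not optimized the logarithmic factors or the running time, and both are large.

Our starting point is the work of Klopp and Zadik \cite{KZ26} on node-private community detection. Their score has large worst-case sensitivity. They run the Exponential Mechanism \cite{MT07} on an envelope of bounded-degree graphs, where the sensitivity is small, and extend it to all inputs by the lemma of Borgs, Chayes, Smith and Zadik \cite{BCSZ18}. They then balance the number of near-optimal candidates against the sensitivity, and convert the resulting score slack into accuracy.

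For distances, congestion plays the role of degree. The cost of a flow that puts at most $\mu$ units on each edge has sensitivity $\mu$. A shortest-path tree lies far outside this envelope, but it can be brought inside in steps. Any $N$ paths with congestion below $2\mu$ can be cut at $N/\mu$ \emph{relay} vertices so that their final pieces have congestion below $\mu$. There are about $n^{N/\mu}$ relay sets and the sensitivity is $O(\mu)$. The Exponential Mechanism therefore selects relays with slack $O(N\log n/\eps)$, which is logarithmic per path for every $\mu$. Once the distances to the relays are released, they act as new sources, and we halve $\mu$.

As described, this takes exponential time. Two further ingredients make it efficient. First, we relax the choice of relays to a linear program and sample from a log-concave version of the Exponential Mechanism. This reveals only the relays that carry a large amount of flow. Second, we discard half of the candidate relays at random. Flow that is spread over many light relays survives this step and becomes twice as concentrated, so after logarithmically many repetitions almost all of it has been revealed.

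Several of these tools have precedents. Capacitated flows were introduced as Lipschitz extensions in \cite{KNRS13,RS16}. Convex relaxations were used to implement the Exponential Mechanism efficiently in \cite{HKM22}, and a polynomial-time counterpart of \cite{KZ26} appears in \cite{MKLZ26}. Repeated uniform halving is familiar from matrix sparsification \cite{CLM15}. The passage from few sources to all pairs is the hub argument of \cite{CGK23,FLL22}.

\paragraph{Paper organization.}
Section~\ref{sec:setting} sets up the model and the two main tools. Section~\ref{sec:upper} describes the algorithm and states its guarantees. Section~\ref{sec:lower} proves the lower bound for $k$ sources, and Section~\ref{sec:conclusion} lists open problems. The remaining proofs are in the appendices.

\paragraph{Notation.}
We write $a_+=\max\{a,0\}$, and compare vectors coordinatewise. Logarithms are natural. The notation $\tO,\widetilde\Omega,\widetilde\Theta$ hides powers of $\log n$, $\log(1/\delta)$ and $\log(1/\beta)$, where $\beta$ is the failure probability. Throughout, $0<\eps\le1$ and $0<\delta,\beta\le1/2$.

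\section{Getting started: Distances under privacy}\label{sec:setting}

\subsection{Model and accuracy}

Let $G=(V,E)$ be a public simple directed graph with at most $n$ vertices, where $n\ge2$. The private input is $w\in\R_{\ge0}^E$. The length of a path $P$ is $w(P)=\sum_{e\in P}w_e$, and $d_w(u,v)$ is the distance from $u$ to $v$. Paths are simple and may be \emph{trivial}, that is, consist of one vertex. Reachability is public, so we only consider pairs at finite distance. The \emph{error} of an algorithm is its largest absolute error over the requested pairs.

An undirected graph is handled by replacing each edge by two arcs, running the algorithm on $w/2$, and doubling the output. Polynomial time means polynomial in $n$, $1/\eps$, $\log(1/\delta)$, $\log(1/\beta)$ and the bit length of $w$. As is customary, we ignore the rounding of continuous random variables.

\subsection{Weight-level differential privacy}

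\begin{definition}
Weights $w,w'$ are \emph{neighbors} if $\|w-w'\|_1\le1$. A mechanism $\mathcal M$ is $(\eps,\delta)$-DP if $\bbP(\mathcal M(w)\in S)\le e^\eps\,\bbP(\mathcal M(w')\in S)+\delta$ for all neighbors and all events $S$. It is $\eps$-DP if this holds with $\delta=0$.
\end{definition}

We use three standard facts \cite{DR14}. Adding independent Laplace noise of scale $1/\eps$ to every weight is $\eps$-DP. The adaptive composition of $k$ mechanisms that are $(\eps/k)$-DP is $\eps$-DP. The adaptive composition of $k$ mechanisms that are $\eps/\sqrt{8k\log(1/\delta)}$-DP is $(\eps,\delta)$-DP.

\subsection{An efficient Exponential Mechanism}

The next lemma privately maximizes a concave score. It loses only a logarithm of the dimension, because both the output and the optimality are measured coordinate by coordinate.

\begin{lemma}[Proximal Exponential Mechanism]\label{lem:prox}
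Let $\cX$ be a public nonempty polytope, and let $A$ be a public linear map that sends $\cX$ into a known cube of side $D$ in $\R^J$. Let $\phi_w:\cX\to\R$ be continuous and concave, with $|\phi_w(x)-\phi_{w'}(x)|\le\Delta$ for all $x$ and all neighbors $w,w'$. Fix $0<\eps_0\le1$, $\tau>0$ and $\ell\ge1$.

There is an $\eps_0$-DP mechanism whose output $u\in\R^J$ has the following property. With probability at least $1-4Je^{-\ell}$ there exist $x^\star\in\cX$ and $\xi\in\R^J$ such that
\[
\|u-Ax^\star\|_\infty\le\tau,\qquad
\|\xi\|_\infty\le\frac{8\Delta\ell}{\eps_0\tau},\qquad
x^\star\in\operatorname*{argmax}_{x\in\cX}\ \bigl\{\phi_w(x)+\langle\xi,Ax\rangle\bigr\}.
\]
The mechanism takes $\mathrm{poly}(J,D/\tau,\ell,1/\eps_0)$ steps, each of which evaluates the function
\begin{equation}\label{eq:h}
h_w(u)=\max_{x\in\cX}\Bigl\{\frac{\eps_0}{4\Delta}\,\phi_w(x)-\frac{\ell}{\tau^2}\,\|u-Ax\|_2^2\Bigr\}.
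\end{equation}
\end{lemma}

The mechanism samples from the density proportional to $e^{h_w}$. This is a supremum of discounted densities, as in the proof of the extension lemma of \cite{BCSZ18}. Taking these densities to be Gaussian, and the score to be concave, makes the supremum log-concave. The point $x^\star$ is used only in the analysis and is never released. We call $\tau$ the \emph{accuracy} and $\xi$ the \emph{tilt}. The proof is in Appendix~\ref{app:prox}.

\subsection{Extension from a low-congestion envelope}\label{sec:routings}

Fix a source $r$, delete the vertices it cannot reach, and write $p(v)=d_w(r,v)$. The algorithm maintains public \emph{prices} $q\in\R^V$. We call them \emph{valid} if $q\ge p$. For valid prices, every walk $P$ from $a$ to $v$ satisfies
\begin{equation}\label{eq:valid}
q_a+w(P)\ge p(v).
\end{equation}

Let $R\subseteq V$ be a set of candidate relays. A \emph{direct route} is a path, which we call its \emph{delivery path}. A \emph{route relayed at $z\in R$} is a path ending at $z$, its \emph{feeder}, followed by a delivery path starting at $z$. Routes may start at any vertex.

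\begin{definition}\label{def:routing}
Let $\mu\ge1$ be an integer. A \emph{$(\mu,R)$-routing} $x$ gives a nonnegative mass to every route. Write $x_{zv}$ for the mass relayed at $z$ and ending at $v$, and $M_z=\sum_vx_{zv}$. We require:
\begin{itemize}
\item[\textup{(R1)}] the mass ending at each vertex is at most $1$;
\item[\textup{(R2)}] each arc carries mass at most $\mu-1$ in delivery paths, and at most $2\mu-1$ in feeders;
\item[\textup{(R3)}] $x_{zv}\le M_z/\mu$ for all $z\in R$ and $v\in V$.
\end{itemize}
\end{definition}

Condition (R3) is a convex way of saying that a relay is shared by at least $\mu$ destinations. It is unaffected if we rescale all routes relayed at one vertex by a common factor.

Given public \emph{rewards} $b\in\R^V$ and a \emph{toll} $\theta\ge0$, the \emph{profit} of a route from $a$ to $v$ of total length $\lambda$ is $b_v-\theta-q_a-\lambda$. Let $\val_w(x;q,\theta)$ be the sum over routes of mass times profit, and let
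\[
\OPT(\mu,R;q,\theta)=\max\bigl\{\val_w(x;q,\theta):\ x\text{ is a }(\mu,R)\text{-routing}\bigr\}.
\]
The constraints do not involve $w$, and by (R2),
\begin{equation}\label{eq:sens}
|\val_w(x;q,\theta)-\val_{w'}(x;q,\theta)|\le3\mu\,\|w-w'\|_1 .
\end{equation}
Hence $\OPT(\mu,\emptyset;q,\theta)$ is Lipschitz on all weights. It equals the uncapacitated optimum whenever some uncapacitated optimizer has congestion below $\mu$. It is thus an explicit Lipschitz extension from that envelope.

A second score certifies prices. For $H\subseteq V$ and $y\in\R^H$, let
\begin{equation}\label{eq:Gamma}
\Gamma_w(y)=\max_f\ \sum_Pf_P\bigl(y_{\mathrm{end}(P)}-q_{\mathrm{start}(P)}-w(P)\bigr).
\end{equation}
Here $f$ ranges over nonnegative masses on nontrivial paths ending in $H$, with mass at most $1$ on each arc. The function $\Gamma_w$ is convex in $y$, and $|\Gamma_w(y)-\Gamma_{w'}(y)|\le\|w-w'\|_1$.

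\section{The upper bound: an efficient estimator via the Exponential Mechanism}\label{sec:upper}

\subsection{The estimator}\label{sec:estimator}

Set $\ell=\lceil20\log(2n/\beta)\rceil$ and
\begin{equation}\label{eq:params}
\eps_0=\frac{\eps}{4\ell^3},\quad
\gamma=\frac1{9\ell^2},\quad
\tau=\frac{\gamma^2}{12\ell},\quad
\nu=\frac{\gamma\tau}6,\quad
\kappa=\frac{64\ell}{\eps_0\nu},\quad
\Lambda=\ell^2\kappa,\quad
B=\frac{2\ell}\eps .
\end{equation}
Every call to Lemma~\ref{lem:prox} uses these values of $\eps_0$ and $\ell$.

\paragraph{Initialization.}
Let $\tilde w_e=(w_e+Z_e+B)_+$, where the $Z_e$ are independent Laplace variables of scale $2/\eps$. Set $q_v=d_{\tilde w}(r,v)$.

\paragraph{Phases and levels.}
Run $\ell$ \emph{phases}, numbered $j=0,\dots,\ell-1$. At the start of phase $j$, set $b_v=q_v-j\Lambda$ for all $v$, and set $\theta=\Lambda$. A phase consists of $\ell$ \emph{levels}, with $\mu=2^{\ell-1},2^{\ell-2},\dots,1$ in turn. At the start of a level, set $R=V$. A level consists of $\ell$ \emph{rounds}.

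\paragraph{One round.}
Steps 1 and 2 are skipped if $R$ is empty, and Step 2 is skipped if $H$ is empty.
\begin{enumerate}
\item \emph{Selection.} Apply Lemma~\ref{lem:prox} to the polytope of $(\mu,R)$-routings, with
\[
Ax=(M_z/\mu)_{z\in R},\qquad\phi_w(x)=\val_w(x;q,\theta-\kappa/4),\qquad\Delta=3\mu,
\]
and accuracy $\tau$. If the output is $u$, let $H=\{z\in R:u_z\ge2\tau\}$.
\item \emph{Pricing.} Apply Lemma~\ref{lem:prox} to the cube $\prod_{z\in H}[q_z-2nB,\,q_z]$, with $A$ the identity,
\[
\phi_w(y)=\nu\sum_{z\in H}y_z-\Gamma_w(y),\qquad\Delta=1,
\]
and accuracy $\kappa/4$. If the output is $u'$, replace $q_z$ by $\min\{q_z,\,u'_z+\kappa/4\}$ for each $z\in H$.
\item \emph{Thinning.} Delete each vertex of $R$ independently with probability $1/2$. Replace $\theta$ by $\theta-\kappa$.
\end{enumerate}
After the last phase, return $q$.

\begin{lemma}[Privacy and running time]\label{lem:private}
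The estimator is $\eps$-DP and runs in polynomial time.
\end{lemma}

\begin{proof}
The quantities $q,b,\theta,\mu,R,H$ are functions of earlier outputs and of coins independent of $w$. Whatever their values, the two scores have the stated sensitivities, by \eqref{eq:sens} and the remark after \eqref{eq:Gamma}. The initialization costs $\eps/2$, and the at most $2\ell^3$ calls to Lemma~\ref{lem:prox} cost $\eps/2$ in total.

The ratio of cube side to accuracy is $n/\tau$ in Step 1 and $8nB/\kappa\le8n$ in Step 2. It remains to evaluate \eqref{eq:h}. We write it as a convex quadratic program of polynomial size, which can be solved in polynomial time \cite{KTK80}.

In Step 1, use one arc flow for the direct routes. For each relay, use one arc flow for its feeders and one for its delivery paths. Conditions (R1)--(R3) and the score are linear in these flows and in their supplies and demands. Every routing gives such flows. Conversely, since $w\ge0$, we may delete cycles from the flows, decompose them into paths, and pair the feeders and delivery paths at each relay proportionally.

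In Step 2 we have $y_z\le q_z$, so allowing trivial paths in \eqref{eq:Gamma} does not change its value. Flow decomposition and linear programming duality then give
\[
\Gamma_w(y)=\min\Bigl\{\sum_{e\in E}s_e:\ s\ge0,\ \ \pi\le q,\ \ \pi_z\ge y_z\ (z\in H),\ \ \pi_v\le\pi_a+w_e+s_e\ (e=(a,v)\in E)\Bigr\}.
\]
So \eqref{eq:h} is a concave quadratic maximization over $(y,\pi,s)$.
\end{proof}

\subsection{The main theorem: the error of the estimator}

Write $L=\log(2n/\beta)$.

\begin{theorem}[One source]\label{thm:main}
For every graph, source $r$ and weights $w\ge0$, the polynomial-time $\eps$-DP estimator of Section~\ref{sec:estimator} returns, with probability at least $1-\beta$, a vector $q$ such that
\[
d_w(r,v)\le q_v\le d_w(r,v)+O\bigl(L^{14}/\eps\bigr)\qquad\text{for all }v.
\]
\end{theorem}

\paragraph{Proof sketch.}
We track the value of $\OPT$ through a phase. At the start the capacities are irrelevant, and $\OPT$ measures how much the prices could be lowered. At the end only trivial routes are allowed, and $\OPT$ measures how much they have been lowered. Lemma~\ref{lem:cut} shows that halving $\mu$ costs nothing if all relays are available. Lemma~\ref{lem:round} shows that a round removes half of the relays at a small cost, with the slack of the Exponential Mechanism paid out of the toll. So each phase removes a constant fraction of the total error above a slowly rising threshold. The details are in Appendix~\ref{app:main}.

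\begin{corollary}[Several sources]\label{cor:k}
The distances from $k\le2n$ sources, each taken either in $G$ or in its reversal, can be released in polynomial time. With probability at least $1-\beta$ the estimates are upper bounds, and their error is $O(kL^{14}/\eps)$ under $\eps$-DP and $O\bigl(\sqrt{k\log(1/\delta)}\,L^{14}/\eps\bigr)$ under $(\eps,\delta)$-DP.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to each source, with failure probability $\beta/k$ and privacy budget $\eps/k$ or $\eps/\sqrt{8k\log(1/\delta)}$, and compose.
\end{proof}

\begin{corollary}[All pairs]\label{cor:apsd}
On every graph, all distances can be released in polynomial time so that, with probability at least $1-\beta$, the error is
\[
O\Bigl(\frac{n^{1/3}\sqrt{\log(1/\delta)}\,L^{14}}{\eps}\Bigr)\ \text{ under $(\eps,\delta)$-DP},
\qquad
O\Bigl(\frac{n^{1/2}L^{14}}{\eps}\Bigr)\ \text{ under $\eps$-DP}.
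\]
\end{corollary}

\begin{proof}
Let $s\le n$ be a positive integer, and put $\ell'=\log(4n^2/\beta)$, $h=\lceil n\ell'/s\rceil$ and $B'=2\ell'/\eps$. Draw $s$ hubs independently and uniformly from $V$. Using Corollary~\ref{cor:k} with budget $\eps/2$ and failure probability $\beta/2$, release estimates $\hat d(u,z)$ and $\hat d(z,v)$ of the distances to and from every hub $z$. Let $\alpha$ be their error bound. With the remaining budget, release $\tilde w_e=(w_e+Z_e+B')_+$, where $Z_e$ is Laplace of scale $2/\eps$. For the pair $(u,v)$, output the smaller of
\[
\min_{z\text{ a hub}}\bigl\{\hat d(u,z)+\hat d(z,v)\bigr\}
\qquad\text{and}\qquad
\min\bigl\{\tilde w(P):P\text{ a path from $u$ to $v$ with at most $h$ arcs}\bigr\}.
\]
The second quantity is computed by dynamic programming.

Fix one shortest path for each pair. A path with more than $h$ arcs contains no hub with probability at most $e^{-hs/n}\le\beta/(4n^2)$. So, with probability at least $1-\beta$, all these long paths contain a hub, the hub estimates are accurate, and $w_e\le\tilde w_e\le w_e+2B'$ for all $e$. The output then lies between $d_w(u,v)$ and $d_w(u,v)+\max\{2\alpha,2hB'\}$. Since $hB'=O(nL^2/(s\eps))$, the two bounds follow by taking $s=\lceil n^{2/3}\rceil$ and $s=\lceil n^{1/2}\rceil$.
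\end{proof}

\section{The lower bound}\label{sec:lower}

We now show that the dependence on $k$ in Corollary~\ref{cor:k} is optimal under approximate privacy. The argument is not new in substance. The graph is a deterministic variant of the one that Bodwin et al.\ \cite{BDG24} adapted from Bodwin and Hoppenworth \cite{BH23}, and the proof combines their trace computation with a standard tracing argument \cite{DSS15}. We include it to keep track of the number of sources.

\begin{theorem}\label{thm:lower}
There are constants $c,k_0>0$ with the following property. For every power of two $k\ge k_0$ there is a graph with $2k(k+1)$ vertices and $k$ sources such that, if $\delta\le\eps/(4k)$, every $(\eps,\delta)$-DP mechanism that releases the distances from these sources with error at most $\alpha$ and probability at least $2/3$ has
\[
\alpha\ge\frac{c\sqrt k}{\eps\log^{5/2}k}.
\]
\end{theorem}

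\begin{proof}
\textbf{Step 1: Make the distances linear.}
Lemma~\ref{lem:paths} provides a graph with $N\le4k^2$ arcs, $k^2$ pairs using $k$ sources, and a matrix $Q\in\{0,1\}^{k^2\times N}$. For every $\lambda>0$ it also provides weights $w^0$ such that, for all $x\in\{\pm1\}^N$, the distances of these pairs under $w^0+\lambda x$ are $Qw^0+\lambda Qx$. Finally, $Q$ has $\rho\ge c_1k^2/\log k$ singular values of size at least $\sqrt{k/2}$. Let $\Pi$ be the orthogonal projection onto the corresponding right singular vectors.

Set $g=\lceil(400k^2/\rho)^2\rceil=O(\log^2k)$ and $\lambda=\lfloor1/\eps\rfloor/(2g)$. For large $k$ we have $g\le N$ and $\rho\ge48$. Suppose, for a contradiction, that $8k\alpha^2/\lambda^2\le\rho/4$.

\medskip\noindent\textbf{Step 2: Accuracy forces correlation.}
Draw $x$ uniformly and run the mechanism on $w^0+\lambda x$. Let $x'\in\{\pm1\}^N$ be a vector whose distances are closest to the output in $\ell_\infty$, and let $\hat x=\Pi x'$. With probability at least $2/3$ we have $\|Q(x-x')\|_\infty\le2\alpha/\lambda$, and hence
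\[
\|\Pi(x-x')\|_2^2\le\frac2k\cdot k^2\cdot\frac{4\alpha^2}{\lambda^2}\le\frac\rho4 .
\]
The variable $\|\Pi x\|_2^2$ has mean $\rho$ and variance at most $2\rho$, so it is at least $\rho/2$ with probability at least $5/6$. On both events, $2\langle\hat x,x\rangle\ge\|\Pi x\|_2^2-\|\Pi(x-x')\|_2^2\ge\rho/4$. Therefore $\bbE|\langle\hat x,x\rangle|\ge\rho/16$.

\medskip\noindent\textbf{Step 3: Privacy limits correlation.}
Split the arcs into at most $2N/g$ blocks of size at most $g$. Resampling $x$ on a block $I$ changes the weights by at most $\lfloor1/\eps\rfloor$ in $\ell_1$. By group privacy, the two output laws satisfy the privacy inequality with parameters $(1,\delta')$, where $\delta'=2\delta/\eps\le N^{-1/2}$. After resampling, the output is independent of the original $x_I$. Since $|\langle\hat x_I,x_I\rangle|\le\sqrt{gN}$, we get
\[
\bbE|\langle\hat x_I,x_I\rangle|\le e\,\bbE\|\hat x_I\|_2+\delta'\sqrt{gN}.
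\]
Summing over blocks, and using Cauchy--Schwarz and $\|\hat x\|_2^2\le N$, gives
\[
\bbE|\langle\hat x,x\rangle|\le\frac{(e\sqrt2+2)N}{\sqrt g}\le\frac{24k^2}{\sqrt g}<\frac\rho{16}.
\]
This contradicts Step 2. So $\alpha>\lambda\sqrt{\rho/(32k)}$, and the claim follows because $\lambda\ge1/(4g\eps)$.
\end{proof}

\begin{corollary}[Two-sided bound]
Let $2k_0\le k\le\sqrt n/2$ and $\delta\le\eps/(4k)$. The optimal $(\eps,\delta)$-DP error for $k$ sources, in the worst case over $n$-vertex graphs, is $\widetilde\Theta(\sqrt k/\eps)$, and it is attained in polynomial time.
\end{corollary}

\begin{proof}
Combine Corollary~\ref{cor:k} with Theorem~\ref{thm:lower} for the largest power of two not exceeding $k$, adding isolated vertices as needed.
\end{proof}

\section{Conclusion and open problems}\label{sec:conclusion}

Up to logarithmic factors, distances from one source are as easy to release in an arbitrary graph as in a tree, and this can be done in polynomial time under pure privacy. As a consequence, efficient algorithms can release all distances with error polynomially below $\sqrt n$.

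\paragraph{Open problems.}
\begin{enumerate}
\item \textbf{The exponent for all pairs.} It lies between $1/4$ and $1/3$ under approximate privacy, and between $1/4$ and $1/2$ under pure privacy. By Theorem~\ref{thm:lower}, a better general algorithm for few sources will not close the first gap. It would suffice to release distances along $h$-arc paths with error $\tO(\sqrt h)$ rather than $\tO(h)$.
\item \textbf{A practical algorithm.} We expect that the exponent $14$ in Theorem~\ref{thm:main} can be reduced considerably. It would also be useful to avoid general log-concave sampling.
\end{enumerate}

\appendix

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

\subsection{Halving the congestion with relays}

\begin{lemma}\label{lem:cut}
For all $\mu\ge1$ and all $q,b,\theta$, we have $\OPT(\mu,V;q,\theta)\ge\OPT(2\mu,\emptyset;q,\theta)$.
\end{lemma}

\begin{proof}
The right-hand side is a minimum-cost flow problem with integer capacities: $2\mu-1$ on arcs and $1$ at destinations. It therefore has an integral optimum. Since $w\ge0$, we may cancel directed cycles. We obtain paths of unit mass, with distinct endpoints, whose union is acyclic.

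Process the arcs of this union in reverse topological order, so that on each path later arcs are processed first. When we process $e=(a,z)$, count the paths through $e$ that have not yet been cut. If there are at least $\mu$, cut all of them at $z$, so that each becomes a route relayed at $z$ whose feeder ends with $e$. Paths that are never cut become direct routes. The total profit is unchanged.

Condition (R1) and the bound on feeders are inherited from the flow. Suppose that an arc $e$ lies on the delivery path of some route. That path was uncut both just before and just after $e$ was processed. So fewer than $\mu$ uncut paths used $e$ at that time, and these include every route whose delivery path uses $e$. This gives (R2). Finally, every relay in use has $M_z\ge\mu$ and $x_{zv}\le1$, which gives (R3).
\end{proof}

\subsection{The slack in one round}

\begin{lemma}\label{lem:round}
Suppose that a round starts with $p\le q\le p+2nB$ and $\theta\ge\kappa$, and ends with prices $q'$ and relay set $R'$. Let $\omega_v=(b_v-p(v))_+$ and $U=\sum_v\omega_v$. With probability at least $1-7n^2e^{-\ell}$, we have $p\le q'\le q$ and
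\[
\OPT(\mu,R';q',\theta-\kappa)\ge\OPT(\mu,R;q,\theta)-3\gamma U .
\]
\end{lemma}

\begin{proof}
If $R$ is empty, only the toll changes and the claim is clear. Otherwise write $O=\OPT(\mu,R;q,\theta)$. By \eqref{eq:valid}, a route ending at $v$ has profit at most $\omega_v$, so $O\le U$ by (R1). We work on the event that the calls to Lemma~\ref{lem:prox} succeed, which fails with probability at most $8ne^{-\ell}$.

\medskip\noindent\textbf{Step 1: The hidden routing.}
Let $x$ and $\xi$ be the routing and the tilt that Lemma~\ref{lem:prox} provides in the selection step. The tilt adds $\xi_z/\mu$ to the profit of each route relayed at $z$, and by \eqref{eq:params},
\[
\frac{|\xi_z|}\mu\le\frac{24\ell}{\eps_0\tau}\le\frac\kappa4 .
\]
The score uses the toll $\theta-\kappa/4$. So the tilted profit of every route lies between its profits at the tolls $\theta$ and $\theta_1:=\theta-\kappa/2$. Since $x$ maximizes the tilted score,
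\begin{equation}\label{eq:hidden}
\val_w(x;q,\theta_1)\ge O .
\end{equation}

Let $F_z$ be the total profit, at toll $\theta_1$, of the routes of $x$ relayed at $z$. Deleting all these routes preserves (R1)--(R3). Their total tilted profit is therefore nonnegative, and so $F_z\ge0$.

When $M_z>0$, let $c_z$ be the mass-weighted average of $q_{\mathrm{start}(P)}+w(P)$ over the feeders $P$ of these routes. When $M_z=0$, let $c_z=p(z)$. Then $c_z\ge p(z)$ by \eqref{eq:valid}. A delivery path from $z$ to $v$ has length at least $p(v)-p(z)$, and $\theta_1\ge0$. Hence
\[
F_z+M_z\bigl(c_z-p(z)\bigr)\le\sum_vx_{zv}\,\omega_v .
\]
Both terms on the left are nonnegative, so (R1) and (R3) give
\begin{equation}\label{eq:three}
\sum_zM_z\bigl(c_z-p(z)\bigr)\le U,\qquad\sum_zF_z\le U,\qquad0\le F_z\le\frac{M_z}\mu\,U .
\end{equation}
Finally, the accuracy of the selection step gives
\begin{equation}\label{eq:heavy}
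M_z\ge\tau\mu\quad(z\in H),\qquad M_z\le3\tau\mu\quad(z\in R\setminus H).
\end{equation}

\medskip\noindent\textbf{Step 2: The new prices are valid.}
If $H$ is empty, Steps 2 and 3 of this proof are vacuous. Otherwise the tilt in the pricing step has norm at most $32\ell/(\eps_0\kappa)=\nu/2$. So there is a vector $y$ with $\|u'-y\|_\infty\le\kappa/4$ that maximizes
\[
\sum_{z\in H}\nu_zy_z-\Gamma_w(y)\quad\text{over the cube, where}\quad\nu_z\in[\nu/2,\,3\nu/2].
\]
By hypothesis, the restriction $p|_H$ lies in the cube. As long as $y_z\le p(z)$, every path ending at $z$ has a nonpositive coefficient in \eqref{eq:Gamma}, by \eqref{eq:valid}. In that range $\Gamma_w$ does not depend on $y_z$. If we had $y_z<p(z)$, raising $y_z$ to $p(z)$ would therefore increase the objective. Thus $y\ge p|_H$, and
\begin{equation}\label{eq:newprice}
p(z)\le q'_z\le y_z+\kappa/2\qquad(z\in H).
\end{equation}

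\medskip\noindent\textbf{Step 3: The new prices replace the feeders.}
Let $S=\sum_{z\in H}M_z(y_z-c_z)_+$. Take the feeders of the relays $z\in H$ with $y_z>c_z$, and divide their masses by $2\mu$. Discard the trivial ones, whose coefficients $y_z-q_z$ are nonpositive. By (R2) the result is feasible in \eqref{eq:Gamma}, so $\Gamma_w(y)\ge S/(2\mu)$.

On the other hand $\Gamma_w(p|_H)=0$, and comparing $y$ with $p|_H$ gives $\Gamma_w(y)\le\frac{3\nu}2\sum_{z\in H}(y_z-p(z))$. Using \eqref{eq:heavy} and then \eqref{eq:three},
\[
S\le\frac{3\nu}\tau\sum_{z\in H}M_z\bigl(y_z-p(z)\bigr)\le\frac\gamma2\,(S+U).
\]
Hence $S\le\gamma U$.

Now remove the feeder of every route relayed in $H$, turning it into a direct route. This preserves (R1)--(R3). We evaluate the result at the prices $q'$ and the toll $\theta-\kappa=\theta_1-\kappa/2$. By \eqref{eq:newprice}, the routes formerly relayed at $z\in H$ have total profit
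\[
F_z+M_z\bigl(c_z-q'_z+\kappa/2\bigr)\ge F_z-M_z(y_z-c_z)_+ .
\]
The profit of every other route has not decreased. By \eqref{eq:hidden}, the total profit is at least $O-\gamma U$, even if the routes relayed at $z\in R\setminus H$ are credited only with $F_z$.

\medskip\noindent\textbf{Step 4: Light relays survive thinning.}
For each $z\in R\setminus H$, double the mass of the routes relayed at $z$ if $z\in R'$, and delete them otherwise. The factor is $1+\sigma_z$, where the $\sigma_z$ are independent uniform signs. They are independent of everything constructed so far. Condition (R3) is preserved.

Consider one constraint in (R1) or (R2), with capacity $C$. If $C=0$, it continues to hold. Otherwise let $a_z$ be the load that the routes relayed at $z\in R\setminus H$ place on it. In (R1) we have $a_z\le3\tau$, by (R3) and \eqref{eq:heavy}. In (R2) we have $a_z\le M_z\le3\tau\mu$, since paths are simple, and $C\ge\mu/2$. In both cases $a_z\le6\tau C$ and $\sum_za_z\le C$, so $\sum_za_z^2\le6\tau C^2$. Hoeffding's inequality gives
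\[
\bbP\Bigl(\sum_z\sigma_za_z>\gamma C\Bigr)\le\exp\Bigl(-\frac{\gamma^2}{12\tau}\Bigr)=e^{-\ell}.
\]
Similarly, \eqref{eq:three} and \eqref{eq:heavy} give $\sum_{z\in R\setminus H}F_z^2\le3\tau U^2$. So $\sum_{z\in R\setminus H}\sigma_zF_z\ge-\gamma U$, except with probability $e^{-\ell}$.

There are at most $n+2|E|+1\le3n^2$ such events. If none of them fails, dividing all masses by $1+\gamma$ yields a $(\mu,R')$-routing of value at least
\[
\frac{O-2\gamma U}{1+\gamma}\ge O-3\gamma U,
\]
where we used $O\le U$. The total failure probability is at most $(8n+3n^2)e^{-\ell}\le7n^2e^{-\ell}$.
\end{proof}

\subsection{From score slack to maximum error}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Privacy and running time were established in Lemma~\ref{lem:private}. Consider the event that $|Z_e|\le B$ for all $e$, that the conclusion of Lemma~\ref{lem:round} holds in every round, and that $R$ is empty at the end of every level.

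The first condition gives $p\le q\le p+2nB$ and $q_r=0$ after the initialization, and each successful round preserves these properties. Each round also starts with $\theta\ge\kappa$, because a phase has $\ell^2$ rounds. So Lemma~\ref{lem:round} applies throughout, and the event fails with probability at most
\[
n^2e^{-\ell}+7n^2\ell^3e^{-\ell}+n\ell^22^{-\ell}\le9n^2\ell^32^{-\ell}\le\beta .
\]
We work on this event.

For prices $q$ and $t\ge0$, define the error above $t$ by
\[
U_q(t)=\sum_v\bigl(q_v-p(v)-t\bigr)_+ .
\]
Consider phase $j$. Let $t=j\Lambda$, and let $q$ and $q'$ be the prices at its start and end. The rewards are $b=q-t$, so the quantity $U$ of Lemma~\ref{lem:round} equals $U_q(t)$ throughout the phase.

Since $2^\ell-1\ge n$ and $q_r=0$, we can send one unit along a shortest path from $r$ to every vertex for which this is profitable. Therefore
\[
\OPT(2^\ell,\emptyset;q,\Lambda)\ge U_q(t+\Lambda).
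\]
At each level we apply Lemma~\ref{lem:cut} once and Lemma~\ref{lem:round} $\ell$ times. The total loss is at most $3\gamma\ell^2U_q(t)=U_q(t)/3$. At the end we have $\mu=1$, $R=\emptyset$ and $\theta=0$, so only trivial direct routes are feasible. Hence
\[
\sum_v(q_v-q'_v-t)_+=\OPT(1,\emptyset;q',0)\ge U_q(t+\Lambda)-\tfrac13U_q(t).
\]

For $a,a'\ge0$ we have $(a-t)_++(a'-t)_+\le(a+a'-t)_+$. Taking $a=q_v-q'_v$ and $a'=q'_v-p(v)$, and summing over $v$, gives
\[
U_{q'}(t)\le\tfrac43U_q(t)-U_q(t+\Lambda).
\]
Now $U_{q'}(t+\Lambda)$ is at most $U_{q'}(t)$, and it is also at most $U_q(t+\Lambda)$. Averaging these two bounds,
\[
U_{q'}(t+\Lambda)\le\tfrac23\,U_q(t).
\]

Initially $U_q(0)\le2n^2B$. After $\ell$ phases the output therefore satisfies $U_q(\ell\Lambda)\le(2/3)^\ell\,2n^2B\le B\le\Lambda$. So $0\le q_v-p(v)\le(\ell+1)\Lambda$ for all $v$. By \eqref{eq:params}, $\kappa=O(\ell^{11}/\eps)$ and $(\ell+1)\Lambda=O(\ell^{14}/\eps)$.
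\end{proof}

\section{Auxiliary results}

\subsection{Proof of Lemma~\ref{lem:prox}}\label{app:prox}

We use the following sampler of Bassily, Smith and Thakurta, which is based on the grid walk of Applegate and Kannan \cite{AK91}.

\begin{lemma}[{\cite[Section 6]{BST14}}]\label{lem:sampler}
Let $h$ be concave and $K$-Lipschitz on a cube of side $D'$ in $\R^J$, and let $0<\zeta\le1$. With $\mathrm{poly}(J,KD',1/\zeta)$ steps and evaluations of $h$, one can sample from a law whose density is everywhere within a factor $e^{\pm\zeta}$ of the probability density on the cube proportional to $e^h$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:prox}]
Put $\eta=\eps_0/(4\Delta)$ and $\sigma^2=\tau^2/(2\ell)$, so that
\[
h_w(u)=\max_{x\in\cX}\Bigl\{\eta\,\phi_w(x)-\frac{\|u-Ax\|_2^2}{2\sigma^2}\Bigr\}.
\]
The expression in braces is jointly concave in $(u,x)$, so $h_w$ is concave. Since $A\cX$ is bounded, $e^{h_w}$ is integrable over $\R^J$. Let $x(u)$ be a maximizer, and let $g(u)=u-Ax(u)$.

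\medskip\noindent\textbf{Step 1: The residual is small.}
Keeping $x(u)$ fixed while moving $u$ gives, for all $v\in\R^J$,
\begin{equation}\label{eq:shift}
h_w(u+v)\ge h_w(u)-\frac{\langle v,g(u)\rangle}{\sigma^2}-\frac{\|v\|_2^2}{2\sigma^2}.
\end{equation}
Together with concavity, this shows that $h_w$ is differentiable and $g=-\sigma^2\nabla h_w$. In particular, $g$ does not depend on the choice of maximizer.

Let $u$ have density proportional to $e^{h_w}$ on $\R^J$. Exponentiate \eqref{eq:shift} and integrate over $u$. Translation invariance of Lebesgue measure gives
\[
\bbE\exp\bigl(-\langle v,g(u)\rangle/\sigma^2\bigr)\le\exp\bigl(\|v\|_2^2/(2\sigma^2)\bigr).
\]
So each coordinate of $g(u)$ is sub-Gaussian with parameter $\sigma$, and $\bbP(\|g(u)\|_\infty>\tau)\le2Je^{-\ell}$.

\medskip\noindent\textbf{Step 2: The maximizer solves a tilted problem.}
Fix $x'\in\cX$ and move from $x(u)$ a fraction $s$ of the way towards $x'$. The objective cannot increase. Using the concavity of $\phi_w$ and letting $s\downarrow0$, we get
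\[
\eta\bigl(\phi_w(x')-\phi_w(x(u))\bigr)+\frac{\langle g(u),Ax'-Ax(u)\rangle}{\sigma^2}\le0 .
\]
Thus $x^\star=x(u)$ maximizes $\phi_w(x)+\langle\xi,Ax\rangle$ for $\xi=g(u)/(\eta\sigma^2)$. If $\|g(u)\|_\infty\le\tau$, then $\|\xi\|_\infty\le\tau/(\eta\sigma^2)=8\Delta\ell/(\eps_0\tau)$.

\medskip\noindent\textbf{Step 3: Sampling and privacy.}
Enlarge the given cube by $\tau$ in every direction. The enlarged cube is public and contains every $u$ with $\|g(u)\|_\infty\le\tau$. Conditioning on it can therefore only increase the probability of that event. On this cube, $h_w$ is Lipschitz with constant $\sqrt J(D+2\tau)/\sigma^2$. The mechanism applies Lemma~\ref{lem:sampler} with $\zeta=\eps_0/4$, which gives the stated running time. Its failure probability is at most $e^\zeta\cdot2Je^{-\ell}\le4Je^{-\ell}$.

For neighbors $w,w'$ we have $|h_w-h_{w'}|\le\eps_0/4$ everywhere. The two normalized densities on the cube are therefore within a factor $e^{\eps_0/2}$. The sampler contributes a further factor $e^{2\zeta}=e^{\eps_0/2}$.
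\end{proof}

\subsection{A path system with many large singular values}

\begin{lemma}\label{lem:paths}
Let $k\ge2$ be a power of two. There is a graph with $2k(k+1)$ vertices and $N$ arcs, $k^2\le N\le4k^2$, and there are $k^2$ paths starting at $k$ sources, with the following properties. Let $Q$ be their path--arc incidence matrix.
\begin{enumerate}
\item For every $\lambda>0$ there is $w^0$ such that, for all $x\in\{\pm1\}^N$, the weights $w^0+\lambda x$ are nonnegative and all $k^2$ paths are shortest paths.
\item At least $c_1k^2/\log k$ singular values of $Q$ are at least $\sqrt{k/2}$, where $c_1>0$ is an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
The vertices are the pairs $(t,y)$ with $0\le t\le k$ and $0\le y<2k$. For $1\le t\le k$, let $\rev(t)\in\{0,\dots,k-1\}$ be obtained by reversing the $\log_2k$ binary digits of $t-1$. Put $W=3k\lambda$. There is a flat arc from $(t-1,y)$ to $(t,y)$ with base weight $W$. When $y+1<2k$, there is also a climbing arc from $(t-1,y)$ to $(t,y+1)$ with base weight $W(1+\rev(t))$.

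For $0\le y,i<k$, let $P_{y,i}$ start at $(0,y)$ and climb exactly at the steps $t$ with $\rev(t)<i$. Every path from $(0,y)$ to $(k,y+i)$ has $k$ arcs and climbs $i$ times. So every such path other than $P_{y,i}$ has base length larger by at least $W>2k\lambda$. This proves the first property.

For the second, we bound the overlaps. Paths with the same $i$ and different $y$ are disjoint. Suppose that $d=i'-i>0$. The height of $P_{y',i'}$ minus that of $P_{y,i}$ starts at $y'-y$. It increases by one at each of the $d$ steps with $\rev(t)\in[i,i')$, and is constant at all other steps. So the paths can meet only if $-d\le y'-y\le0$. Their common arcs occupy consecutive steps, none of which has $\rev(t)\in[i,i')$.

The interval $[i,i')$ contains an aligned dyadic block of size $2^a>d/4$. The steps $t$ with $\rev(t)$ in this block form a residue class modulo $k/2^a$. Hence the two paths share at most $4k/d$ arcs. It follows that every row of $QQ^\top$ has squared norm at most
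\[
k^2+2\sum_{d=1}^{k}(d+1)\frac{16k^2}{d^2}=O(k^2\log k).
\]
Thus $\operatorname{tr}(QQ^\top)=k^3$ and $\operatorname{tr}\bigl((QQ^\top)^2\bigr)=O(k^4\log k)$. Of the $k^2$ eigenvalues of $QQ^\top$, those below $k/2$ sum to at most $k^3/2$. By Cauchy--Schwarz, the number of remaining eigenvalues is at least $(k^3/2)^2/O(k^4\log k)$, as claimed.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AK91} D.~Applegate and R.~Kannan. Sampling and integration of near log-concave functions. \emph{STOC}, 1991.

\bibitem{BST14} R.~Bassily, A.~Smith and A.~Thakurta. Private empirical risk minimization: efficient algorithms and tight error bounds. \emph{FOCS}, 2014. Full version: arXiv:1405.7085.

\bibitem{BDG24} G.~Bodwin, C.~Deng, J.~Gao, G.~Hoppenworth, J.~Upadhyay and C.~Wang. The discrepancy of shortest paths. \emph{ICALP}, 2024. arXiv:2401.15781.

\bibitem{BH23} G.~Bodwin and G.~Hoppenworth. Folklore sampling is optimal for exact hopsets: confirming the $\sqrt n$ barrier. \emph{FOCS}, 2023.

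\bibitem{BCSZ18} C.~Borgs, J.~Chayes, A.~Smith and I.~Zadik. Revealing network structure, confidentially: improved rates for node-private graphon estimation. \emph{FOCS}, 2018.

\bibitem{CGK23} J.~Y.~Chen, B.~Ghazi, R.~Kumar, P.~Manurangsi, S.~Narayanan, J.~Nelson and Y.~Xu. Differentially private all-pairs shortest path distances: improved algorithms and lower bounds. \emph{SODA}, 2023. See also arXiv:2203.16476 and arXiv:2204.02335.

\bibitem{CLM15} M.~B.~Cohen, Y.~T.~Lee, C.~Musco, C.~Musco, R.~Peng and A.~Sidford. Uniform sampling for matrix approximation. \emph{ITCS}, 2015.

\bibitem{DFL25} M.~Dinitz, C.~Fan, J.~Liu, J.~Upadhyay and Z.~Zou. A generalized binary tree mechanism for differentially private approximation of all-pair distances. arXiv:2504.03354, 2025.

\bibitem{DR14} C.~Dwork and A.~Roth. The algorithmic foundations of differential privacy. \emph{Foundations and Trends in Theoretical Computer Science}, 9(3--4), 2014.

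\bibitem{DSS15} C.~Dwork, A.~Smith, T.~Steinke, J.~Ullman and S.~Vadhan. Robust traceability from trace amounts. \emph{FOCS}, 2015.

\bibitem{FLL22} C.~Fan, P.~Li and X.~Li. Private graph all-pairwise-shortest-path distance release with improved error rate. \emph{NeurIPS}, 2022.

\bibitem{HKM22} S.~B.~Hopkins, G.~Kamath and M.~Majid. Efficient mean estimation with pure differential privacy via a sum-of-squares exponential mechanism. \emph{STOC}, 2022.

\bibitem{KNRS13} S.~P.~Kasiviswanathan, K.~Nissim, S.~Raskhodnikova and A.~Smith. Analyzing graphs with node differential privacy. \emph{TCC}, 2013.

\bibitem{KZ26} O.~Klopp and I.~Zadik. Node-private community detection in stochastic block models. arXiv:2604.09078, 2026.

\bibitem{KTK80} M.~K.~Kozlov, S.~P.~Tarasov and L.~G.~Khachiyan. The polynomial solvability of convex quadratic programming. \emph{USSR Computational Mathematics and Mathematical Physics}, 20(5), 1980.

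\bibitem{MKLZ26} L.~Marchis, O.~Klopp, P.-L.~Loh and I.~Zadik. Near-optimal node-private community estimation in polynomial-time. arXiv:2607.09441, 2026.

\bibitem{MT07} F.~McSherry and K.~Talwar. Mechanism design via differential privacy. \emph{FOCS}, 2007.

\bibitem{RS16} S.~Raskhodnikova and A.~Smith. Lipschitz extensions for node-private graph statistics and the generalized exponential mechanism. \emph{FOCS}, 2016.

\bibitem{Sea16} A.~Sealfon. Shortest paths and distances with differential privacy. \emph{PODS}, 2016.

\bibitem{Sea20} A.~Sealfon. Open problem: private all-pairs distances. DifferentialPrivacy.org, 2020.

\bibitem{RED26} A recursive edge decomposition framework for private distance estimation and beyond. arXiv:2612.16185, 2026.

\bibitem{Pre24} A simple, nearly-optimal algorithm for differentially private all-pairs shortest distances. arXiv:2407.06913, 2024.

\end{thebibliography}

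\end{document}
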